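# Limits of finite depth subfactors: torsion, property (T) and quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract** We give a necessary condition for a subfactor planar algebra to be a limit of finite depth ones. Either the traces of the rotation on the limit correlate with a nontrivial root of unity, or the indices approach from below and the limit fails property (T).

We then apply this to quantum groups. No planar algebra containing the representation category of a Drinfeld–Jimbo quantum group $G_q$, with $q>0$ and $q\neq1$, is such a limit. Consequently, below any index bound, a finite depth planar algebra containing a quantum group planar algebra can agree with it only to bounded depth. For $SU_q(2)$ this depth is the supertransitivity.

## Contents

1. Introduction
2. Background
3. Obstructions to approximation
4. Applications

A. Facts about roots of unity and Jones–Wenzl projections

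# 1 Introduction

The classification of subfactors of small index proceeds by eliminating infinite families of candidate principal graphs. Haagerup [Haa94] began this programme, Morrison, Penneys, Peters and Snyder [MPPS10] eliminated several "weeds" using triple point obstructions, and the classification now reaches index $5\frac14$ [AMP15]. Number theory eliminates all but finitely many members of any family obtained by lengthening the legs of a fixed graph [AY09, CMS10, CG18]. Liu [Liu15] showed that an infinite family proposed by Bisch and Haagerup has only three members. Each of these arguments uses detailed knowledge of the graphs.

The same question lies behind all of them. An infinite family of bounded index has a subsequence converging to some planar algebra (see §2.1), so one wants to know which planar algebras are limits of finite depth ones. Two sources of limits are familiar. The $A_n$ planar algebras converge to Temperley-Lieb at index 4, and more generally the quantum group subfactors of Wenzl and Xu [Wen98, Xu98] converge to Wassermann subfactors as the level grows. At index 6, finite quotients of $\mathbb Z/2*\mathbb Z/3$ give infinitely many Bisch–Haagerup subfactors [BH96]. Our first result says that every limit shares a feature with one of these.

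For an object $W$ of the even part, write $\nu_m(W)$ for the trace of the rotation on $\operatorname{Hom}(1,W^{\otimes m})$. We say $W$ has <u>torsion</u> if, for some root of unity $\theta\ne1$, the averages $\frac1M\sum_{m=1}^M\theta^{-m}\nu_m(W)$ have a nonzero limit.

**Theorem 1.1** *Suppose finite depth subfactor planar algebras of indices $\lambda_i$ converge to a planar algebra $\mathcal P$ of index $\lambda$. After passing to a subsequence, either*

(a) *$\lambda_i=\lambda$ for all $i$, and $V\otimes\bar V$ has torsion for every non-invertible simple object $V$ of the even part of $\mathcal P$, or*

(b) *$\lambda_i<\lambda$ for all $i$, and the even part of $\mathcal P$ does not have property (T).*

Let $G$ be a compact connected simple Lie group with trivial center, and let $q>0$. A nontrivial irreducible representation $V$ of the universal cover of $G$ gives a subfactor planar algebra $\mathcal P(G_q,V)$ with even part $\operatorname{Rep}(G_q)$. Our main result is the following.

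**Theorem 1.2** *If the even part of $\mathcal P$ contains $\operatorname{Rep}(G_q)$ as a full tensor subcategory, for some $G$ and some $q\ne1$, then $\mathcal P$ is not a limit of finite depth planar algebras.*

*If finite depth planar algebras converge to $\mathcal P(G_1,V)$, their indices are eventually less than $(\dim V)^2$, and the degrees of these indices over $\mathbb Q$ tend to infinity.*

The first statement covers $\mathcal P(G_q,V)$ itself and its free or tensor product with any planar algebra. Nothing is assumed about the approximating graphs beyond the part that converges. The second statement is a quantum form of Turing's theorem [Tur38] that a nonabelian connected compact Lie group cannot be approximated by finite groups.

**Corollary 1.3** *For every $G$, $V$ and $M$ there is an $n$ with the following property. If a finite depth subfactor planar algebra of index at most $M$ contains $\mathcal P(G_q,V)$ for some $q>0$, then its $n$-box space is strictly larger than that of $\mathcal P(G_q,V)$.*

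When $V$ is the two dimensional representation of $SU(2)$, this bounds the supertransitivity of finite depth subfactors with index in $[4,M]$.

*Remark.* These results fall short of the absolute bound on supertransitivity that Jones asked about (see [JMS14]). Our $n$ depends on $M$, we do not compute it, and we say nothing about infinite depth planar algebras near a quantum group.

Section 2 recalls the background. Section 3 proves two obstructions and combines them to obtain Theorem 1.1. Section 4 applies them to quantum groups. In rank at least two we use Arano's property (T) theorem. In rank one property (T) fails, and we prove a spectral gap for the approximating subfactors instead. Two elementary estimates are deferred to the appendix.

# 2 Background

## 2.1 Convergence of planar algebras

All planar algebras are subfactor planar algebras, and in particular spherical. The even part $\mathcal C(\mathcal P)$ is a unitary tensor category. It is generated by the self-dual object $X\otimes\bar X$, where $X$ is the strand, and it is a fusion category exactly when $\mathcal P$ has finite depth. We write $d(W)$ for dimension and $\langle Y\rangle$ for the full tensor subcategory generated by $Y$.

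**Definition 2.1** *We say $\mathcal P^{(i)}$ <u>converges</u> to $\mathcal P$ if for each $n$ there are linear isomorphisms $\mathcal P_{n,\pm}\to\mathcal P^{(i)}_{n,\pm}$, defined for large $i$, under which the involution and the action of every tangle converge.*

Every sequence of bounded index has a convergent subsequence. Indeed the box spaces have bounded dimensions, and in orthonormal bases each tangle has bounded structure constants, because nonzero projections have unnormalized trace at least 1.

Projections in $\mathcal P$ lift to nearby projections in $\mathcal P^{(i)}$ by functional calculus. Thus each object $W$ of $\mathcal C(\mathcal P)$ has approximants $W_i$, with $d(W_i)\to d(W)$ and $\nu_m(W_i)\to\nu_m(W)$. Any finite list of fusion multiplicities is shared by the approximants for large $i$.

## 2.2 Rotation and the center

Let $\mathcal C$ be a unitary fusion category of global dimension $D$. Dimensions in $\mathcal C$ are cyclotomic integers [ENO05]. Let $Z$ range over the simple objects of the Drinfeld center, with unitary half-braidings $c_{W,Z}$ and twists $\theta_Z$, which are roots of unity. Write $[Z:W]=\dim\operatorname{Hom}_{\mathcal C}(W,Z)$ and define

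$$\mu_W=\sum_Z\frac{d(Z)}{D}\,[Z:W]\,\delta_{\theta_Z}.$$

This is a positive measure on the circle, of mass $d(W)$. Ng and Schauenburg [NS07, Theorem 4.1] proved

$$\nu_m(W)=\int\theta^m\,d\mu_W(\theta)\qquad(m\ge1).\tag{2.1}$$

Taking $W=1$ shows that $\theta_Z=1$ whenever $[Z:1]\neq0$.

If $\mathcal P$ is a limit of finite depth planar algebras, (2.1) shows that the measures $\mu_{W_i}$ converge weakly to a measure $\mu_W$ with the Fourier coefficients $\nu_m(W)$. Then $W$ has torsion exactly when $\mu_W$ has an atom at a root of unity other than 1.

For $v\in\operatorname{Hom}(1,Z)$ put

$$v_W=c_{W,Z}(1_W\otimes v)\colon W\to Z\otimes W,$$

which is natural in $W$. Closing off the $W$ strand of $v_W$ gives a vector $\pi_Z(W)v$. This defines a $*$-representation $\pi_Z$ of the fusion algebra on $\operatorname{Hom}(1,Z)$, and (see [Ost15, Theorem 2.13])

$$\sum_Z\frac{d(Z)}{D}\operatorname{Tr}\pi_Z(W)=\dim\operatorname{Hom}(1,W).\tag{2.2}$$

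The right side is a faithful trace. So for every character $\chi$ of the fusion algebra there are $Z$ and a unit vector $v$ with $\pi_Z(W)v=\chi(W)v$ for all $W$. The natural endomorphism

$$\Phi_W=(v^*\otimes1_W)\,v_W\tag{2.3}$$

is a contraction. It acts on each simple summand $U$ of $W$ by the scalar $\chi(U)/d(U)$.

## 2.3 Property (T)

We follow Popa and Vaes [PV15, §§3–5]. A function $\omega$ on simple objects is a <u>cp-multiplier</u> if, for every $W$, the element $\sum_U\omega(U)P_U$ of $\operatorname{End}(W\otimes\bar W)$ has positive Fourier transform. Here $P_U$ is the isotypic projection. This condition is closed under convergence of planar algebras. In a fusion category, $\chi/d$ is a cp-multiplier for every character $\chi$.

A category has <u>property (T)</u> if every net of cp-multipliers converging pointwise to 1 converges uniformly.

**Theorem 2.2** ([Ara17], with [PV15, §§5–6]) *If $G$ has rank at least two and $q\ne1$, then $\operatorname{Rep}(G_q)$ has property (T).*

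The categories $\operatorname{Rep}(G_q)$ are obtained from $\operatorname{Rep}(G)$ by inserting Drinfeld's associator, which depends continuously on $q$ [NT13, Chapter 4]. In particular $\mathcal P(G_q,V)$ is continuous in $q$ in the sense of Definition 2.1.

# 3 Obstructions to approximation

Write $\phi$ for Euler's function and $\zeta_e$ for a primitive $e$-th root of unity. Let $E_e\colon\mathbb Q^{\mathrm{ab}}\to\mathbb Q(\zeta_e)$ be the average over Galois conjugates. Lemma A.1 shows that for a root of unity $\theta$,

$$|E_e(\theta)|\le\phi(e)/\phi(\operatorname{ord}\theta).\tag{3.1}$$

## 3.1 The torsion obstruction

Galois conjugation of sums of twists was used by Ostrik [Ost03] to classify fusion categories of rank two. The point of the next estimate is that it does not depend on the rank or the global dimension.

**Theorem 3.1** (Torsion obstruction) *Let $\mathcal C$ be a unitary fusion category whose dimensions lie in $\mathbb Q(\zeta_e)$. Let $V$ be a simple object of dimension $d>1$, and let $R$ be the finite set of roots of unity $\theta\ne1$ with $\phi(\operatorname{ord}\theta)\le2\phi(e)d^2$. Then*

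$$\mu_{V\otimes\bar V}(R)\ge\tfrac12(1-d^{-2}).$$

**Proof** Write $V\otimes\bar V=1\oplus A$. The idea is that $\mu_A$ has a large atom at 1 but has first moment zero, and roots of unity of large order cannot account for the cancellation.

Fix $Z$, let $H=\operatorname{Hom}(1,Z)$, and let $h_Z=\dim H$. The map

$$H\oplus H\to\operatorname{Hom}(V,Z\otimes V),\qquad(v,w)\mapsto v\otimes1_V+w_V$$

has Gram matrix

$$\begin{pmatrix}d&\pi_Z(V)\\ \pi_Z(V)^*&d\end{pmatrix}.$$

Its rank is $2h_Z-k_Z$, where $k_Z$ is the multiplicity of $d^2$ as an eigenvalue of the positive operator $\pi_Z(V\otimes\bar V)$. The target has dimension $h_Z+[Z:A]$. Hence

$$[Z:A]\ge h_Z-k_Z\ge h_Z-d^{-2}\operatorname{Tr}\pi_Z(V\otimes\bar V).$$

Multiply by $d(Z)/D$ and sum over those $Z$ with $h_Z\neq0$, all of which have trivial twist. By (2.2) we get $\mu_A(\{1\})\ge1-d^{-2}$.

Since $V$ is simple, $\nu_1(A)=\dim\operatorname{Hom}(1,A)=0$. The masses of $\mu_A$ lie in $\mathbb Q(\zeta_e)$, so applying $E_e$ to (2.1) gives

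$$0=\sum_\theta\mu_A(\{\theta\})\,E_e(\theta).$$

Off $R\cup\{1\}$ we have $|E_e(\theta)|\le1/(2d^2)$ by (3.1), and the total mass is $d^2-1$. Therefore

$$1-d^{-2}\le\mu_A(R)+\frac{d^2-1}{2d^2},$$

which gives the result. □

## 3.2 The obstruction from Galois conjugates

As in [CMS10, CG18], we use the structure of cyclotomic integers with bounded conjugates. Loxton [Lox72] proved that a cyclotomic integer whose conjugates have absolute value at most $M$ is a sum of at most $L(M)$ roots of unity. We combine this with the equidistribution of torsion points, which is the elementary case of Bilu's theorem [Bil97].

**Proposition 3.2** *Let $d_i\to d$ be real cyclotomic integers, each at least the absolute value of all its conjugates. After passing to a subsequence, either $d_i=d$ for all $i$, or else $d_i<d$ for all $i$ and there is an $\epsilon>0$ such that every $t\in[d-\epsilon,d]$ is a limit of conjugates of the $d_i$.*

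**Proof** Passing to a subsequence, write $d_i=f(z_i)$, where $z_i$ is a torsion point of a fixed torus $\mathbb T^L$ and $f$ is the sum of the coordinates. We may assume $z_i\to z_\infty$. By a diagonal argument we may also assume that for each $k\in\mathbb Z^L$, the root of unity $z_i^k$ either is eventually a constant $c(k)$ or has order tending to infinity.

The $k$ of the first kind form a finitely generated group $\Lambda$. Choose $e$ with $c(k)^e=1$ on $\Lambda$, and let

$$T=\{z\in\mathbb T^L: z^k=c(k)\text{ for all }k\in\Lambda\}.$$

This is a coset of a closed subgroup, and it contains $z_i$ for large $i$.

The uniform measure on the conjugates of $z_i$ over $\mathbb Q(\zeta_e)$ has Fourier coefficients $E_e(z_i^k)$. By (3.1) these tend to $c(k)$ for $k\in\Lambda$ and to zero otherwise. So these measures converge to Haar measure on $T$. Every value of $f$ on $T$ is therefore a limit of conjugates of the $d_i$, and in particular is real and at most $d$.

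Let $T_0$ be the component of $T$ containing $z_\infty$. It contains $z_i$ for large $i$. Then $f(T_0)$ is a closed interval with right endpoint $d$, containing $d_i$ for large $i$. If $d_i=d$ infinitely often we are in the first case. Otherwise the interval is nondegenerate and we are in the second. □

## 3.3 Combining the two obstructions

Theorem 1.1 is the case $Y=X\otimes\bar X$ of the following.

**Theorem 3.3** *Suppose finite depth planar algebras converge to $\mathcal P$, and $Y$ is a nonzero self-dual object of $\mathcal C(\mathcal P)$. After passing to a subsequence, one of the following holds.*

(a) *We have $d(Y_i)=d(Y)$ for all $i$, and $V\otimes\bar V$ has torsion for every non-invertible simple $V$ in $\langle Y\rangle$.*

(b) *We have $d(Y_i)<d(Y)$ for all $i$. Every $t$ in some interval $[d(Y)-\epsilon,d(Y)]$ is a limit of values $\chi_i(Y_i)$, where $\chi_i$ is a real character of the fusion algebra of $\langle Y_i\rangle$. Moreover $\langle Y\rangle$ does not have property (T).*

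**Proof** The fusion matrix of $Y_i$ on $\langle Y_i\rangle$ is an irreducible nonnegative integer matrix. Its Perron–Frobenius eigenvalue is $d(Y_i)$, with eigenvector given by the dimensions. So Proposition 3.2 applies to $d(Y_i)$. Since this eigenvalue is simple, all dimensions in $\langle Y_i\rangle$ lie in $\mathbb Q(d(Y_i))$.

Suppose $d(Y_i)=d(Y)$. Then all these dimensions lie in a single field $\mathbb Q(\zeta_e)$. Given $V$, Theorem 3.1 provides a fixed finite set of nontrivial roots of unity to which $\mu_{V_i\otimes\bar V_i}$ assigns mass bounded away from zero. The weak limit $\mu_{V\otimes\bar V}$ then has an atom in this set, proving (a).

In the other case, take $\chi_i$ to be suitable Galois conjugates of the dimension character. Fix $t<d(Y)$ in the interval, and shrink $\epsilon$ so that $t>0$. Along a subsequence the ratios $\chi_i(U_i)/d(U_i)\in[-1,1]$ converge for every simple $U$ in $\langle Y\rangle$. The limit is a cp-multiplier $\omega_t$ satisfying

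$$\sum_U\frac{\dim\operatorname{Hom}(U,Y^{\otimes k})\,d(U)}{d(Y)^k}\,\omega_t(U)=\Big(\frac t{d(Y)}\Big)^k.$$

The coefficients on the left form a probability distribution. Fixing $k$ and letting $t\to d(Y)$ shows that $\omega_t\to1$ pointwise. Fixing $t$ and letting $k\to\infty$ shows that $\inf\omega_t\le0$. So the convergence is not uniform, and property (T) fails. □

# 4 Applications

Throughout this section, finite depth planar algebras converge to $\mathcal P$, and $\operatorname{Rep}(G_q)$ is a full tensor subcategory of $\mathcal C(\mathcal P)$. Every nontrivial self-dual representation $Y$ of $G_q$ generates $\operatorname{Rep}(G_q)$, since $G$ is simple with trivial center. We eliminate the alternatives in Theorem 3.3 in turn.

## 4.1 Eliminating torsion

**Proposition 4.1** *No object of $\operatorname{Rep}(G_q)$ has torsion. Hence alternative (a) does not occur.*

**Proof** The rotation on $\operatorname{Hom}(1,W^{\otimes m})$ has order dividing $m$ and varies continuously with $q$. So its trace is independent of $q$. At $q=1$ it is the cyclic permutation, and

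$$\nu_m(W)=\int_G\operatorname{ch}_W(g^m)\,dg.$$

The Weyl integration formula turns this into an integral over the maximal torus against a fixed trigonometric polynomial. Once $m$ is large, only the zero weight of $W$ contributes. Thus $\nu_m(W)$ is eventually constant, and $W$ has no torsion. □

This proves the second statement of Theorem 1.2. Take $Y=V\otimes\bar V$, whose approximants have dimension equal to the index. Every subsequence has a further subsequence satisfying (b), so the indices are eventually less than $(\dim V)^2$. Their degrees tend to infinity because there are only finitely many algebraic integers of bounded degree with bounded conjugates.

## 4.2 Eliminating higher rank

If $G$ has rank at least two and $q\ne1$, alternative (b) contradicts Theorem 2.2. Together with Proposition 4.1, this proves Theorem 1.2 for such $G$.

## 4.3 Eliminating rank one

Now let $G=SO(3)$ and $q>1$, so that $\operatorname{Rep}(G_q)$ is the even part of Temperley-Lieb with loop value $\delta=q+q^{-1}$. Write $[j]_q=(q^j-q^{-j})/(q-q^{-1})$. Put $V_j=f^{(2j)}$ and $A=V_1$.

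Suppose $\mathcal C$ is a unitary fusion category receiving a unitary tensor functor from $\operatorname{Rep}(G_q)$. We use the same names for the images. Let $n$ be the least positive integer with $\operatorname{Hom}_{\mathcal C}(1,V_n)\ne0$. For $a+b<n$, every morphism $V_a\to V_b$ is Temperley-Lieb, so $V_a$ is simple when $2a<n$. Since $\mathcal C$ has finitely many simple objects, $n$ is finite.

We show that for large $n$, no character can be close to the dimension without being extremely close to it. As in Jones's quadratic tangles [Jon12], the argument evaluates diagrams with few vertices using Temperley-Lieb alone.

**Theorem 4.2** *For each compact set $I\subset(1,\infty)$ there are constants $\beta,K>0$ with the following property. Let $q\in I$ and $n\ge K$. Suppose $\chi$ is a real character of the fusion algebra of $\mathcal C$ with $\chi(A)=[3]_s$, where $\sqrt q\le s\le q$. Then $\rho=s^2/q^2$ satisfies*

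$$\rho^{n/2}\big(1-\rho^2-Kq^{-n/2}\big)\le Kq^{-\beta n}.\tag{4.1}$$

**Proof** We will construct a very short vector whose inner product with a unit vector is roughly the left side of (4.1). Implied constants depend only on $I$. Let $B>1$ be the constant of Lemma A.2, and choose $0<\beta<1/10$ with $B^\beta\le q^{1/5}$ on $I$. Set

$$m=\lceil(1+\beta)n/2\rceil,\qquad l=\lfloor n/5\rfloor,\qquad J_0=2m-n.$$

For large $n$ we have $m<n$, $4l<n$, $2(m-l+1)<n$ and $J_0<2l-2$.

Since $V_j$ is a polynomial in $A$, we have $\chi(V_j)=[2j+1]_s$. Thus

$$\omega_j:=\frac{\chi(V_j)}{d(V_j)}=\kappa\rho^j\big(1+O(s^{-4j})\big),\qquad\kappa=\frac{1-q^{-2}}{1-s^{-2}}\ge1.\tag{4.2}$$

Choose $Z$, $v$ and $\Phi$ for $\chi$ as in (2.3).

*A small summand of $V_m$.* The object $V_n$ is a summand of $V_m\otimes V_{n-m}$, so $\operatorname{Hom}(V_{n-m},V_m)\ne0$. Since $V_{n-m}$ is simple, there is a projection $p\le f^{(2m)}$ in $\operatorname{End}(A^{\otimes m})$ with $\operatorname{Tr}p=[2(n-m)+1]_q$. For $0\le a\le m$ define

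$$\xi_a=(1_Z\otimes p)\,\big(v_{A^{\otimes a}}\otimes1_{A^{\otimes(m-a)}}\big)\,p,$$

and use the inner product $\langle\xi,\eta\rangle=\operatorname{Tr}(\eta^*\xi)/\operatorname{Tr}p$.

By naturality $\xi_m=v_{A^{\otimes m}}\,p$, which is a unit vector. In $\langle\xi_a,\xi_m\rangle$, the line joining $v$ to $v^*$ crosses the last $m-a$ copies of $A$. These are projected onto $V_{m-a}$, which is simple for $a=l,l-1$. So for these $a$ the inner product is $\omega_{m-a}$. Put $y=\xi_l-\rho\,\xi_{l-1}$. Then (4.2) gives

$$\langle y,\xi_m\rangle=\kappa\rho^{m-l}\big(1-\rho^2+O(q^{-n/2})\big).\tag{4.3}$$

*Inner products near the left edge.* Let $a,b\in\{l-1,l\}$. Bend the lower strands of $p$ up around its left side, obtaining $\hat p\in\operatorname{Hom}(1,V_m\otimes V_m)$. The diagram for $\langle\xi_a,\xi_b\rangle$ consists of two copies of $p$ joined along all their strands. The line from $v$ to $v^*$ crosses the $a+b$ copies of $A$ nearest the bend. Hence

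$$\langle\xi_a,\xi_b\rangle=\frac{\hat p^{\,*}\,(1\otimes\Phi_{A^{\otimes(a+b)}}\otimes1)\,\hat p}{\hat p^{\,*}\hat p}.$$

Because $2(a+b)<n$, the operator $\Phi_{A^{\otimes(a+b)}}$ is the Temperley-Lieb element acting by $\omega_j$ on each copy of $V_j$. Its compression to $V_m\otimes V_m=\bigoplus_{k=0}^{2m}V_k$ therefore acts on $V_k$ by a scalar $c_k(a,b)\in[-1,1]$.

Let $w_k$ be the proportion of $\|\hat p\|^2$ lying in $V_k$, so that

$$\langle\xi_a,\xi_b\rangle=\sum_kw_k\,c_k(a,b),\qquad\sum_kw_k=1.$$

By the definition of $n$, we have $w_k=0$ for $0<k<n$. Pairing $p$ with $f^{(2m)}$ gives

$$w_0=\frac{\operatorname{Tr}p}{[2m+1]_q}\le q^{-2J_0}.$$

For $k\ge n$ put $J=2m-k\le J_0$. The inclusion of $V_k$ in $V_m\otimes V_m$ has $J$ nested cups at the bend. By Lemma A.2, it is within $O(B^Jq^{-2l})$ of a morphism whose middle $a+b$ copies of $A$ factor through $V_{a+b-J}$. On that morphism $\Phi$ acts by $\omega_{a+b-J}$. Thus

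$$c_k(a,b)=\omega_{a+b-J}+O(q^{-n/5}).$$

*The length of $y$.* With $j=2l-J$, the contribution of such a $k$ to $\|y\|^2$ is $w_k$ times

$$\omega_j-2\rho\,\omega_{j-1}+\rho^2\omega_{j-2}+O(q^{-n/5}).$$

The leading terms in (4.2) cancel. The remaining terms are $O(s^{-4j})=O(q^{-n/5})$. Therefore

$$\|y\|^2\le4w_0+O(q^{-n/5})=O(q^{-2\beta n}).$$

Cauchy–Schwarz and (4.3) now give (4.1), since $\kappa\geq1$ and $m-l\le n/2$. □

**Proof of Theorem 1.2 in rank one** Apply Theorem 3.3 with $Y=A$. By Proposition 4.1 we are in case (b).

For large $i$, the spaces $\operatorname{Hom}(1,A_i^{\otimes k})$ for $0\le k\le4$ have dimensions $1,0,1,1,3$. The trivalent vertex of $A_i$ generates a $*$-closed, hence nondegenerate, pivotal subcategory. By [MPS17, Theorem A], a trivalent category whose 4-boundary space has dimension at most 3 is $SO(3)_{q'}$ for some $q'$, or else $OSp(1|2)$, which has loop value $-1$. So $\langle A_i\rangle$ receives a unitary tensor functor from $\operatorname{Rep}(G_{q_i})$, where $[3]_{q_i}=d(A_i)$ and $q_i\to q$.

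The dimensions of $\operatorname{Hom}(1,A_i^{\otimes k})$ eventually agree with those in $\operatorname{Rep}(G_q)$, for each $k$. Hence the integers $n_i$ tend to infinity.

Take $\beta$ from Theorem 4.2 for a compact neighborhood of $q$. By (b) there are real characters with $\chi_i(A_i)\to[3]_s$ for some $s$ with $q^{1-\beta}<s<q$. Taking $n_i$-th roots in (4.1) and passing to the limit gives $s/q\le q^{-\beta}$, a contradiction. □

## 4.4 Bounding the depth of agreement

**Proof of Corollary 1.3** Suppose not. Then for each $i$ there is a finite depth $\mathcal P^{(i)}$ of index at most $M$ which contains $\mathcal P(G_{q_i},V)$ and has the same $i$-box space, and hence the same smaller box spaces.

The index is the square of the quantum dimension of $V$. This is at least $(\dim V)^2$, and tends to infinity as $q$ tends to $0$ or $\infty$. So we may assume $q_i\to q\in(0,\infty)$. Then $\mathcal P^{(i)}$ converges to $\mathcal P(G_q,V)$. Theorem 1.2 forces $q=1$, and forces the indices to be eventually less than $(\dim V)^2$. This is a contradiction. □

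# A Facts about roots of unity and Jones–Wenzl projections

**Lemma A.1** *Inequality (3.1) holds for every root of unity $\theta$.*

**Proof** Let $N=\operatorname{lcm}(e,\operatorname{ord}\theta)$. The trace of $\theta$ from $\mathbb Q(\zeta_N)$ to $\mathbb Q(\zeta_e)$ is a product of sums, one for each prime dividing $N$. For a prime not dividing $e$, the factor is a Ramanujan sum equal to $0$ or $-1$. For a prime dividing $e$, it is a single root of unity if the prime divides $N$ and $e$ to the same power, and is zero otherwise. So the trace has absolute value at most 1. The degree of the extension is $\phi(N)/\phi(e)\ge\phi(\operatorname{ord}\theta)/\phi(e)$. □

The next lemma is a version of estimates of Vergnioux; see the appendix of [VV07]. We abbreviate $[j]=[j]_q$ and write $1_r$ for $r$ Temperley-Lieb strands.

**Lemma A.2** *Let $I\subset(1,\infty)$ be compact. There are constants $B,C>1$ such that the following holds for $q\in I$. Let $a,b\le m$ and $0\le J<2\min(a,b)$, and put $k=2m-J$. Define*

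$$u=(1_k\otimes\cup_J\otimes1_k)f^{(2k)},\qquad\iota=(f^{(2m)}\otimes f^{(2m)})u,$$
$$u'=(1_{2m-2a}\otimes f^{(2a)}\otimes f^{(2b)}\otimes1_{2m-2b})u,$$

*where $\cup_J$ denotes $J$ nested cups. Then $\iota$ is a multiple of an isometry, the middle $2a+2b$ strands of $u'$ factor through $f^{(2(a+b-J))}$, and*

$$\|\iota-u'\|\le C\,B^Jq^{-2\min(a,b)}\,\|\iota\|.$$

**Proof** The first two assertions follow from the irreducibility and absorption properties of the Jones–Wenzl projections.

Wenzl's recursion gives $f^{(r+t)}\otimes1-f^{(r+t+1)}=ww^*$ for an isometry $w$ from $f^{(r+t-1)}$. Applying the recursion also to $f^{(t+1)}$, we find

$$w^*(1_r\otimes f^{(t+1)})w=1-\frac{[t][r+t+1]}{[t+1][r+t]}=\frac{[r]}{[t+1][r+t]}\le q^{-2t}.$$

Summing over successive values of $t$ shows that, for any $\eta$ fixed by $1_r\otimes f^{(t+c)}$,

$$\big\|(f^{(r+t)}\otimes1_c)\eta-f^{(r+t+c)}\eta\big\|\le\frac{q^{-t}}{1-q^{-1}}\,\|\eta\|.$$

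Apply this to the right half of $u$ with $r=J$ and $t=2b-J$. Apply its mirror image to the left half with $t=2a-J$. Since $\|u\|=\delta^{J/2}$, we obtain

$$\|\iota-u'\|\le\frac2{1-q^{-1}}\,q^{J-2\min(a,b)}\,\delta^{J/2}.$$

Finally, the formula for theta networks [KL94] and the bounds $q^{j-1}\le[j]\le q^{j-1}/(1-q^{-2})$ give

$$\|\iota\|^2=\prod_{j=1}^J\frac{[2k+1+j][j]}{[k+j]^2}\ge\big(q(1-q^{-2})^2\big)^J.$$

Dividing the last two estimates proves the lemma. □

# References

[AMP15] N. Afzaly, S. Morrison, D. Penneys, *The classification of subfactors with index at most $5\frac14$*, Mem. Amer. Math. Soc. 284 (2023).

[Ara17] Y. Arano, *Comparison of unitary duals of Drinfeld doubles and complex semisimple Lie groups*, Comm. Math. Phys. 351 (2017).

[AY09] M. Asaeda, S. Yasuda, *On Haagerup's list of potential principal graphs of subfactors*, Comm. Math. Phys. 286 (2009).

[BH96] D. Bisch, U. Haagerup, *Composition of subfactors: new examples of infinite depth subfactors*, Ann. Sci. École Norm. Sup. 29 (1996).

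[Bil97] Y. Bilu, *Limit distribution of small points on algebraic tori*, Duke Math. J. 89 (1997).

[CG18] F. Calegari, Z. Guo, *Abelian spiders and real cyclotomic integers*, Trans. Amer. Math. Soc. 370 (2018).

[CMS10] F. Calegari, S. Morrison, N. Snyder, *Cyclotomic integers, fusion categories, and subfactors*, Comm. Math. Phys. 303 (2011).

[ENO05] P. Etingof, D. Nikshych, V. Ostrik, *On fusion categories*, Ann. of Math. 162 (2005).

[Haa94] U. Haagerup, *Principal graphs of subfactors in the index range $4<[M:N]<3+\sqrt2$*, in Subfactors, World Scientific (1994).

[JMS14] V. Jones, S. Morrison, N. Snyder, *The classification of subfactors of index at most 5*, Bull. Amer. Math. Soc. 51 (2014).

[Jon12] V. Jones, *Quadratic tangles in planar algebras*, Duke Math. J. 161 (2012).

[KL94] L. Kauffman, S. Lins, *Temperley-Lieb recoupling theory and invariants of 3-manifolds*, Princeton (1994).

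[Liu15] Z. Liu, *Composed inclusions of $A_3$ and $A_4$ subfactors*, Adv. Math. 279 (2015).

[Lox72] J. Loxton, *On the maximum modulus of cyclotomic integers*, Acta Arith. 22 (1972).

[MPPS10] S. Morrison, D. Penneys, E. Peters, N. Snyder, *Subfactors of index less than 5, part 2: triple points*, Internat. J. Math. 23 (2012).

[MPS17] S. Morrison, E. Peters, N. Snyder, *Categories generated by a trivalent vertex*, Selecta Math. 23 (2017).

[NS07] S.-H. Ng, P. Schauenburg, *Frobenius–Schur indicators and exponents of spherical categories*, Adv. Math. 211 (2007).

[NT13] S. Neshveyev, L. Tuset, *Compact quantum groups and their representation categories*, Soc. Math. France (2013).

[Ost03] V. Ostrik, *Fusion categories of rank 2*, Math. Res. Lett. 10 (2003).

[Ost15] V. Ostrik, *Pivotal fusion categories of rank 3*, Mosc. Math. J. 15 (2015).

[PV15] S. Popa, S. Vaes, *Representation theory for subfactors, λ-lattices and C\*-tensor categories*, Comm. Math. Phys. 340 (2015).

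[Tur38] A. Turing, *Finite approximations to Lie groups*, Ann. of Math. 39 (1938).

[VV07] S. Vaes, R. Vergnioux, *The boundary of universal discrete quantum groups, exactness, and factoriality*, Duke Math. J. 140 (2007).

[Wen98] H. Wenzl, *C\* tensor categories from quantum groups*, J. Amer. Math. Soc. 11 (1998).

[Xu98] F. Xu, *Standard λ-lattices from quantum groups*, Invent. Math. 134 (1998).
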